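\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Ex}[Th]{Example}
\newcommand{\Co}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rad}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zol}{\.Zo{\l}\c{a}dek}
\newcommand{\bx}{\ \ \ \ $\Box$}
\title{On The Center Problem For Cubic Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the Poincar\'e Center-Focus problem for all planar cubic vector
fields whose terms of degree three satisfy an explicit non-resonance
condition. The condition holds almost everywhere and does not involve the
quadratic terms. Such a field has a center exactly when it has a Darboux first
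integral built from curves of total degree four, or is reversible with respect
to a line. The proof is based on the action of the braid group on the monodromy
at infinity.
\end{abstract}

\tableofcontents

\section{Introduction.}
{\bf 1.1.} Let $P,Q\in\Co[x,y]$ be polynomials of degree at most three. We
consider the vector field and the associated 1-form
\begin{equation}\label{field}
v=P\partial_x+Q\partial_y,\qquad \omega=P\,dy-Q\,dx .
\end{equation}
Suppose that $v(0)=0$ and that the eigenvalues of the linear part of $v$ are
non-zero and opposite. The origin is a {\em center} if $v$ has a formal first
integral which starts with a non-degenerate quadratic form. By the theorem of
Poincar\'e and Lyapunov, for a real field with imaginary eigenvalues this means
that all nearby trajectories are closed. The Center Problem [P] is to find all
fields with this property.

\medskip\noindent
{\bf 1.2.} For quadratic fields the problem was solved by Dulac [D] in 1908.
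For cubic fields it is open. Complete answers are known for special
subfamilies, e.g., for fields without quadratic terms (Malkin, Sibirskii). As a
rule they are found by computing focal values and decomposing their zero set,
see [RS]. The general cubic field with a fixed linear part has 14 coefficients,
and there this computation has been out of reach.

\Zol\ proposed that every cubic center comes either from a first integral of
Darboux type or from a rational reversing map, and listed 52 families of such
centers [Z1], [Z2]. Experiments over finite fields indicate that the center
variety has more than a hundred further components, and some of these have been
constructed, see [BK], [Bo]. In the direction of necessary conditions,
Ilyashenko (for Hamiltonian fields) and Movasati [Mo] proved that a small
perturbation of a generic logarithmic field which keeps a center is again
logarithmic. These theorems hold in every degree, but are local in the space of
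fields. We obtain a global classification, under an assumption on the terms of
degree three alone.

\medskip\noindent
{\bf 1.3.} Let $P_j,Q_j$ be the homogeneous parts of $P,Q$ of degree $j$. Put
$$
\omega_j=P_j\,dy-Q_j\,dx,\qquad \rad=x\partial_x+y\partial_y,\qquad
F_j=\omega_j(\rad),\qquad F=F_3 .
$$
If the quartic form $F$ is a product $\ell_1\ell_2\ell_3\ell_4$ of pairwise
non-proportional linear forms, then expansion in partial fractions gives
\begin{equation}\label{top}
\omega_3=F\sum_{i=1}^4\lambda_i\frac{d\ell_i}{\ell_i},\qquad
\lambda_1+\lambda_2+\lambda_3+\lambda_4=1 .
\end{equation}
The $\lambda_i$ are the {\em characteristic numbers} of the singular points of
$v$ at infinity.

\begin{Def}\label{nr}
The field $v$ is called non-resonant if
\begin{itemize}
\item[{\rm (1)}] $F$ is a product of four pairwise non-proportional linear
forms;
\item[{\rm (2)}] none of the numbers $\lambda_i$ is rational;
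\item[{\rm (3)}] whenever, for some numbering, $\lambda_1-\lambda_2$ and
$\lambda_3-\lambda_4$ are both rational, they are both zero.
\end{itemize}
\end{Def}

The excluded forms $\omega_3$ lie on countably many algebraic hypersurfaces.
So they have measure zero, both among complex and among real forms.

\begin{Th}\label{main}
Let $v$ be a non-resonant cubic field which vanishes at the origin and has
non-zero opposite eigenvalues there. The origin is a center if and only if at
least one of the following holds.
\begin{itemize}
\item[{\rm (a)}] There are polynomials $f_1,\dots,f_p$ with
$\sum\deg f_j=4$ and numbers $c_j$ such that
$$
\omega=f_1\cdots f_p\sum_{j=1}^p c_j\frac{df_j}{f_j}.
$$
In particular, $f_1^{c_1}\cdots f_p^{c_p}$ is a first integral.
\item[{\rm (b)}] In suitable linear coordinates $P(x,-y)=-P(x,y)$ and
$Q(x,-y)=Q(x,y)$.
\end{itemize}
\end{Th}

In case (a) the characteristic numbers are the $c_j$, each repeated $\deg f_j$
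times. In case (b) they form two equal pairs. Thus if they are distinct, a
center exists only when the first integral is a product of powers of four
affine functions.

\begin{Cor}\label{zar}
{\rm (1)} The conclusion of Theorem \ref{main} holds for all $\omega_3$ in a
Zariski open set which contains every non-resonant form.\\
{\rm (2)} If an irreducible component of the cubic center variety contains a
non-resonant field, then its generic point satisfies {\rm (a)} or {\rm (b)}.
\end{Cor}

So all the other components of the center variety, known or not, are confined
to finitely many resonances. We do not classify those components.

\medskip\noindent
{\bf 1.4.} Our starting point is the approach of Brudnyi [B], who treats the
Center Problem as a question on monodromy with values in a group of formal
power series. We apply it along the line at infinity. We show that a cubic
field with a center can be deformed, among cubic fields, so that its four
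singular points at infinity move and its monodromy does not change. Hence the
orbit of the monodromy under the braid group is finite-dimensional. We
determine all such orbits, and then recover the field from its monodromy.

Several of the tools are borrowed. The monodromy at infinity is a classical
object, see [IY]. Our deformation is an unfolding in the sense of
G\'omez-Mont [GM] and Mattei [Ma]. The relation between isomonodromic
deformations and braid orbits is familiar for linear equations [DM], [Co], and
the flows in Section 4 are analogs of Goldman's twist flows [G]. The closest
predecessor of Theorem \ref{orbits} is the factorization theorem of Claudon,
Loray, Pereira and Touzet [CLPT] for representations of quasi-projective groups
by formal diffeomorphisms; it applies to finite orbits. The principle that
solvable monodromy yields an integrating factor, used in Section 5.1, comes
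from [CLS], [CS].

Section 2 states the intermediate results. They are proved in Sections 3--6.
Theorem \ref{main} and Corollary \ref{zar} are deduced in Section 7.

\section{Monodromy at Infinity in the Center Problem.}
{\bf 2.1.} Throughout Sections 2.1--2.4 the field $v$ is non-resonant. Since
all $\lambda_i\ne0$, the forms $P_3$ and $Q_3$ are coprime. Let $E$ be the line
at infinity, $e_i\in E$ the zero of $\ell_i$, and
$E^*=E\setminus\{e_1,\dots,e_4\}$. By a {\em series} over an open subset of $E$
we mean a formal sum $\sum_{n\ge n_0}g_n$, where $g_n$ is holomorphic on the
corresponding cone in $\Co^2\setminus\{0\}$ and homogeneous of degree $-n$. In
the chart $u=y/x$, $w=1/x$ it is a Laurent series in $w$ with coefficients
holomorphic in $u$. A {\em unit} is a series with $n_0=0$ and with $g_0$
nowhere zero.

Choose the coordinates so that each $e_i$ is a finite point $u=u_i$. We have
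\begin{equation}\label{chart}
w^5\omega=w\mathcal P\,du-\mathcal F\,dw,\qquad
\mathcal P=\sum_j w^{3-j}P_j(1,u),\quad
\mathcal F=\sum_j w^{3-j}F_j(1,u).
\end{equation}
So over $E^*$ the equation $\omega=0$ reads
\begin{equation}\label{ode}
\frac{dw}{du}=\sum_{n=0}^\infty a_n(u)w^{n+1},\qquad
a_0=\sum_{i=1}^4\frac{\lambda_i}{u-u_i}.
\end{equation}
Let $G$ be the group of formal series $g(r)=\mu r+\dots$, $\mu\neq0$, under
composition. The number $\mu$ is the {\em multiplier} of $g$. Let $G_n$ be the
$n$-dimensional algebraic group of jets of such series modulo $r^{n+1}$.

Successive integration gives a first integral of (\ref{ode}),
$$
z=\sum_{n\ge1}z_n(u)w^n,\qquad z_1={\rm const}\cdot\prod(u-u_i)^{-\lambda_i}\ne0 .
$$
It is unique up to replacing $z$ by $g(z)$, $g\in G$, and it continues along
every path in $E^*$. Continuation along a loop $\gamma$ turns $z$ into
$\rho(\gamma)(z)$. The homomorphism $\rho:\pi_1(E^*)\to G$, defined up to
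conjugation, is the {\em monodromy at infinity}. If $z=w$ over the base point,
the coefficients of $\rho(\gamma)$ are finite combinations of iterated
integrals of the functions $a_nz_1^{-n}$, as in [B]. They therefore depend
holomorphically on $v$, and {\em polynomially} on $v$ when $\omega_3$ is fixed.

We will need the usual formal normal form at the points $e_i$.

\begin{Lm}\label{local}
There is a unique formal invariant curve $u=\varphi_i(w)$ with
$\varphi_i(0)=u_i$. Near $e_i$ every branch of $z$ has the form $f(\zeta_i)$
with $f\in G$, where
$$
\zeta_i=w\,(u-\varphi_i(w))^{-\lambda_i}\,U,\qquad
\frac{d\zeta_i}{\zeta_i}=\frac{w^4\,U'}{u-\varphi_i(w)}\,\omega ,
$$
and $U,U'$ are units over a disk centered at $e_i$.
\end{Lm}

\noindent
{\bf 2.2.} Join the base point to the points $e_i$ by four simple arcs with no
other common points. The positively oriented loops along these arcs, in their
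cyclic order, have product $1$. We call them a {\em standard system}. Their
images under $\rho$ form a {\em monodromy quadruple} of $v$.

Let $h=(h_1,h_2,h_3,h_4)\in G^4$ satisfy $h_1h_2h_3h_4=1$. The {\em orbit} of
$h$ is the set of quadruples obtained from it by simultaneous conjugation, by
the {\em moves}
$$
(h_i,h_{i+1})\mapsto(h_ih_{i+1}h_i^{-1},\,h_i),\qquad i=1,2,3,
$$
and by their inverses. The moves define an action of the braid group. The orbit
of $h$ contains $(h_4,h_1,h_2,h_3)$, and the monodromy quadruples of a field
form one orbit. Let $X_n(h)\subset G_n^4$ be the Zariski closure of the set of
jets of the elements of the orbit.

\begin{Def}
The quadruple $h$ is of finite type if $\dim X_n(h)-n$ is bounded above as
$n\to\infty$.
\end{Def}

Let $\mathcal C\subset\Co^{14}$ be the {\em center variety}, that is, the set
of cubic fields with a center at the origin and with linear part
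$x\partial_x-y\partial_y$. A linear change of variables and multiplication by a
constant bring any cubic center to this form.

\begin{Prop}\label{flow}
There is a polynomial vector field $D$ on $\Co^{14}$ whose local flow preserves
$\mathcal C$ and has the following property. Along the trajectory of a
non-resonant $v\in\mathcal C$, the numbers $\lambda_i$ and the conjugacy class
of $\rho$ are constant, whereas the cross-ratio of $e_1,\dots,e_4$ has non-zero
derivative.
\end{Prop}

\begin{Th}\label{finite}
The monodromy quadruples of a non-resonant cubic field with a center are of
finite type.
\end{Th}

\noindent
{\bf 2.3.} The next result concerns the group $G$ only. For $k\ge1$ put
$$
A_k=\{g\in G:\ g(r)^{-k}=ar^{-k}+b\ \text{ for some }a,b\in\Co\}.
$$
This subgroup contains all linear maps.

\begin{Th}\label{orbits}
Let $\lambda_1,\dots,\lambda_4$ have sum $1$ and satisfy conditions {\rm (2)},
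{\rm (3)} of Definition \ref{nr}. Let $h$ be a quadruple of finite type with
multipliers $e^{-2\pi i\lambda_j}$. Then at least one of the following holds:
\begin{itemize}
\item[{\rm (i)}] after a conjugation, all $h_j$ lie in one group $A_k$;
\item[{\rm (ii)}] the $\lambda_j$ form two equal pairs, and the orbit of $h$
contains a quadruple $(g_1,g_2,g_1,g_2)$.
\end{itemize}
\end{Th}

\noindent
{\bf 2.4.} The last two theorems lead back from the monodromy to the field. We
call $v$ {\em symmetric} if in suitable affine coordinates $P$ is odd and $Q$
is even in $y$. The axis $y=0$ is not required to pass through the center.

\begin{Th}\label{affine}
If $v$ has a center and $\rho$ takes values in $A_k$, then $v$ satisfies
condition {\rm (a)} of Theorem \ref{main} or is symmetric.
\end{Th}

\begin{Th}\label{symm}
Suppose that the $\lambda_j$ form two equal pairs and that $v$ has a monodromy
quadruple $(g_1,g_2,g_1,g_2)$ with $g_1g_2\neq g_2g_1$. Then $v$ is symmetric.
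\end{Th}

\noindent
{\bf 2.5.} Condition (3) of Definition \ref{nr} cannot be omitted from Theorem
\ref{main}.

\begin{Ex}{\rm
Let $\ell_{1,2}=y\mp x$ and $\ell_{3,4}=y\mp2x$. Take an irrational
$\alpha<-3/2$ and put $\beta=1/2-\alpha$. The cubic form
$$
\widetilde\omega=F\,d\log\big(\ell_1^\alpha\ell_2^\alpha\ell_3^\beta\ell_4^\beta\big)
+x\ell_1\ell_2\,d\log(\ell_1\ell_2/x^3)
$$
is invariant under $y\mapsto-y$. It vanishes at $(-1/4,0)$, with linear part
$\frac14(x+\frac14)\,dx-\frac3{16}(2\alpha+3)\,y\,dy$. So it has a real center
there. Its pullback by $(x,y)\mapsto(\ell_1/\ell_3)\cdot(x,y)$ equals
$(\ell_1/\ell_3)^4\omega$, where
$$
\omega=F\,d\log\big(\ell_1^{\alpha+1}\ell_2^\alpha\ell_3^{\beta-1}\ell_4^\beta\big)
+x\ell_2\ell_3\,d\log(\ell_2\ell_3/x^3).
$$
Hence $\omega$ has a center at $(-1/2,0)$. Its characteristic numbers are
irrational and distinct, so it is not symmetric. If it satisfied (a), the $f_i$
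would be the functions $\ell_i+b_i$. Here $b_2=b_3=0$ by the uniqueness in
Lemma \ref{local}, and $b_1b_4=0$ because $\omega$ has no linear terms at $0$.
But neither $\ell_1$ nor $\ell_4$ divides $\omega(\rad)=F-x\ell_2\ell_3$, so
neither of these two lines is invariant.}
\end{Ex}

\section{Proofs of Results of Sections 2.1 and 2.2.}
{\bf 3.1. Proof of Lemma \ref{local}.} By (\ref{chart}), the curve
$u=\varphi(w)$ is invariant if
$\mathcal F(\varphi,w)=w\varphi'\mathcal P(\varphi,w)$. The $n$-th coefficient
of $\varphi$ enters the coefficient of $w^n$ in this equation with the factor
$\mathcal F_u(u_i,0)(1-n\lambda_i)\neq0$. So $\varphi_i$ exists and is unique.

In the variables $p=u-\varphi_i(w)$ and $w$, the form $w^5\omega$ is a unit
times $p\,dw-w\Lambda\,dp$, where $\Lambda=\sum_{n\ge0}\Lambda_n(p)w^n$ and
$\Lambda_0(0)=\lambda_i$. The series $\zeta_i=wp^{-\lambda_i}U$ is a first
integral if
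$$
pU_p+\Lambda wU_w+(\Lambda-\lambda_i)U=0 .
$$
For $U=\sum U_n(p)w^n$ this prescribes $pU_n'+((n+1)\Lambda_0-\lambda_i)U_n$ in
terms of $U_0,\dots,U_{n-1}$. For $n=0$ there is a holomorphic solution without
zeros. For $n\ge1$ there is a holomorphic solution on the same disk, since
$n\lambda_i\notin\Z$. Finally,
$d\zeta_i/\zeta_i=(1+wU_w/U)(dw/w-\Lambda\,dp/p)$.\bx

\medskip\noindent
{\bf 3.2. Proof of Proposition \ref{flow}.} Let $v$ have linear part
$x\partial_x-y\partial_y$. Put $a=P(x,0)/x-Q(0,y)/y-1$. Then $P=xa+yb$ and
$Q=xc-ya$, where $a,b,c$ are polynomials of degree at most two. Thus
$$
v=xv_1+yv_2,\qquad v_1=a\partial_x+c\partial_y,\quad
v_2=b\partial_x-a\partial_y .
$$
We have $[v,v_2]=x[v_1,v_2]-bv_1+av_2$ and $v(x)=xa+yb$. Therefore
\begin{equation}\label{lax}
\Big[v,\frac{v_2}{x}\Big]=[v_1,v_2]-\frac{b}{x^2}\,v .
\end{equation}
The field $[v_1,v_2]$ again has degree at most three. This is the point at
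which the degree of $v$ matters.

{\em Construction of $D$.} There is a unique series $H=xy+\dots$ without the
monomials $(xy)^j$, $j\ge2$, such that $v(H)=\sum_{k\ge1}V_k\,(xy)^{k+1}$. The
focal values $V_k$ are polynomials on $\Co^{14}$. Let $I$ be the ideal they
generate; its zero set is $\mathcal C$. Over any commutative $\Co$-algebra, a
field with our linear part has a first integral $H_1=xy+\dots$ if and only if
all $V_k$ vanish on it. Indeed, the monomials $(xy)^j$, $j\ge2$, can be removed
from $H_1$ by adding multiples of the powers $H_1^j$.

Let $\mathcal O$ be the quotient of the polynomial ring by $I$, and let $v$ be
the universal field with coefficients in $\mathcal O$. Then $v(H)=0$, that is,
$xv_1(H)=-yv_2(H)$. So $v_2(H)$ is divisible by $x$. Since the linear part of
$v$ is invertible, there is a constant field $B_0$ such that
$v'=[v_1,v_2]+[v,B_0]$ vanishes at the origin. Put $N_0=v_2/x+B_0$. Then
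$N_0(H)$ is a power series, and (\ref{lax}) gives $v(N_0(H))=v'(H)$.

Hence, over $\mathcal O[\eps]/(\eps^2)$, the cubic field $v+\eps v'$ has the
first integral $H-\eps N_0(H)$. We drop its constant term. It has no linear
term, because the field vanishes at $0$ and has invertible linear part. A
linear change of variables, equal to the identity modulo $\eps$, makes its
quadratic term equal to $xy$. The linear part of the field then becomes
$(1+\eps e)(x\partial_x-y\partial_y)$ with $e\in\mathcal O$. Dividing by
$1+\eps e$ we get a field $v+\eps Dv$, where
\begin{equation}\label{D}
Dv=[v_1,v_2]+[v,B]-ev
\end{equation}
and $B$ is an affine field with coefficients in $\mathcal O$.

The field $v+\eps Dv$ has linear part $x\partial_x-y\partial_y$, and all $V_k$
vanish on it. Lift the 14 coefficients of $Dv$ to polynomials. We obtain a
vector field $D$ on $\Co^{14}$ with $D(I)\subset I$. Along a trajectory of $D$
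a finite set of generators of $I$ satisfies a homogeneous linear differential
system. So the flow of $D$ preserves $\mathcal C$.

{\em The monodromy is constant.} Let $v=v(t)$ be a trajectory in $\mathcal C$
through a non-resonant field, with $t$ small. Put $N=v_2/x+B$. By (\ref{lax})
and (\ref{D}), the commutator $[\partial_t+N,v]$ is proportional to $v$. Hence
the form
$$
\Omega=\omega-\Gamma\,dt,\qquad \Gamma=\omega(N)=\det(v_1,v_2)+\omega(B),
$$
which annihilates $v$ and $\partial_t+N$, is integrable. Since $\Gamma$ is a
polynomial of degree at most four in $x,y$, the equation $\Omega=0$ reads
$$
\mathcal F\,dw=w\,(\mathcal P\,du-w^4\Gamma\,dt),
$$
where $w^4\Gamma$ is a polynomial in $u,w$. This equation has a first integral
$\sum_{n\ge1}z_n(u,t)w^n$, $z_1\ne0$. It is unique up to the action of $G$, and
continues along all paths which avoid the points $e_i(t)$. For fixed $t$ it is
a first integral of $v(t)$. So the monodromy does not depend on $t$. In
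particular the multipliers, and with them the $\lambda_i$, are constant.

{\em The cross-ratio varies.} Let $\Gamma_4$ be the part of $\Gamma$ of degree
four. Taking leading terms we get $d\log(z_1w)=-(\omega_3-\Gamma_4\,dt)/F$.
Also $z_1w=C(t)\prod\ell_i^{-\lambda_i}$. Hence
$$
-\Gamma_4=F\Big(\sum\lambda_i\frac{\dot\ell_i}{\ell_i}-\frac{\dot C}{C}\Big).
$$
Suppose that the derivative of the cross-ratio vanishes at $t=0$. Then there is
a linear vector field $B'$ such that $\dot\ell_i-B'(\ell_i)$ is a multiple of
$\ell_i$ for every $i$. By (\ref{top}), $-\Gamma_4=\omega_3(B'+c'\rad)$ for a
constant $c'$.

Let $\bar v_1,\bar v_2$ be the quadratic parts of $v_1,v_2$, so that
$\bar v=x\bar v_1+y\bar v_2$ is the cubic part of $v$. From the definition of
$\Gamma$ we now get $\det(\bar v_1,\bar v_2)=\det(\bar v,B'')$ for a linear
field $B''$. Multiplying by $x$ and by $y$ we find
$$
\det(\bar v,\ \bar v_2-xB'')=\det(\bar v,\ \bar v_1+yB'')=0 .
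$$
The components of $\bar v$ are coprime cubic forms. So the two quadratic fields
$\bar v_2-xB''$ and $\bar v_1+yB''$ vanish. Then $\bar v=0$, a
contradiction.\bx

\medskip\noindent
{\bf 3.3. Proof of Theorem \ref{finite}.} We use, here and in Section 6, a
standard fact:
\begin{itemize}
\item[$(*)$] a non-constant morphism from a smooth connected variety to a
smooth curve maps the fundamental group onto a subgroup of finite index.
\end{itemize}
To see this, restrict the morphism to a curve on which it is non-constant. It
becomes a finite covering after removing finitely many points.

We may assume that $v\in\mathcal C$. Let $\mathcal Z$ be the variety of fields
in $\mathcal C$ having four distinct numbered singular points at infinity, with
the same characteristic numbers as $v$. Let $Z$ be a connected component of the
smooth part of $\mathcal Z$ whose closure contains $v$. The cross-ratio is a
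morphism $s:Z\to M=\Co\setminus\{0,1\}$. It is non-constant by Proposition
\ref{flow}.

Standard systems, taken up to conjugation, form the fibres of a covering
$\widetilde M\to M$. The braid group acts on $\widetilde M$ by deck
transformations, transitively on each fibre. The space $\widetilde M$ has
finitely many components, since $\pi_1(M)$ is the pure mapping class group of
the sphere with four punctures (see [FM]). By $(*)$, the pullback
$\widetilde Z\to Z$ of this covering also has finitely many components. The
braid group permutes them transitively. A point of $\widetilde Z$ determines a
monodromy quadruple up to conjugation, and locally the quadruple can be chosen
to depend holomorphically on the point.

Fix a point $\tilde v^*\in\widetilde Z$, that is, a field $v^*$ with a standard
system. The cubic fields which vanish at $0$ and have the same cubic part as
$v^*$ form an affine space $\Co^{10}$. The jets of all conjugates of their
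quadruples, taken for the fixed standard system, form the image of a morphism
$G_n\times\Co^{10}\to G_n^4$. Let $Y_n$ be the Zariski closure of this image.
It is invariant under conjugation, and $\dim Y_n\le n+10$.

By Proposition \ref{flow}, every field in $Z$ close to $v^*$ is joined by a
short trajectory of $D$ to a field with cross-ratio $s(v^*)$. A linear change
of variables close to the identity, followed by multiplication by a constant,
makes the cubic part of the latter field equal to that of $v^*$; see
(\ref{top}). So at all points of $\widetilde Z$ near $\tilde v^*$ the jet of
the quadruple lies in $Y_n$. By analytic continuation this holds on the whole
component of $\tilde v^*$.

Consequently there are braids $b_1,\dots,b_q$, independent of $n$, such that the
jets of all monodromy quadruples of all fields in $Z$ lie in
$b_1(Y_n)\cup\dots\cup b_q(Y_n)$. By continuity the same is true for $v$.
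Braids act on $G_n^4$ by algebraic automorphisms. So
$\dim X_n(h)\le n+10$ for any monodromy quadruple $h$ of $v$.\bx

\section{Proof of Theorem \ref{orbits}.}
{\bf 4.1.} The Lie algebra of $G$ consists of the formal vector fields
$\sum_{n\ge0}c_nL_n$, where
$$
L_n=r^{n+1}\partial_r,\qquad [L_i,L_j]=(j-i)L_{i+j}.
$$
We write $e^{t\xi}$ for the flow of $\xi$. Thus
$ge^{t\xi}g^{-1}=e^{tg_*\xi}$ and $(e^{t\eta})_*=e^{-t\ad\eta}$. We identify a
number $\mu\neq0$ with the map $r\mapsto\mu r$, and put
$$
g^{[a]}(r)=g(ar)/a,\qquad \Big(\sum c_nL_n\Big)^{[a]}=\sum c_na^nL_n .
$$
For $a=0$ we understand $g^{[0]}$ to be the linear part of $g$.

To $g\in G$ we attach a field $\xi(g)$. If the multiplier of $g$ is not a root
of unity, then $g$ is formally linearizable, and the linearizing coordinate is
unique up to a factor. In this case $\xi(g)$ is the unique $g$-invariant field
$L_0+\dots$, and every $g$-invariant field, or jet of a field, is a multiple of
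it. If the multiplier has finite order $N$, then $\xi(g)$ is the field without
linear term such that $g^N=e^{\xi(g)}$. In both cases:
\begin{itemize}
\item $\xi(fgf^{-1})=f_*\xi(g)$;
\item for a fixed multiplier, the coefficient of $L_n$ in $\xi(g)$ is a
polynomial of weight $n$ in the coefficients of $g$, where the coefficient of
$r^{i+1}$ has weight $i$;
\item the Zariski closure in $G_n$ of the powers of $g$ contains all
$e^{t\xi(g)}$, $t\in\Co$.
\end{itemize}

In the next two lemmas $h$ is any quadruple of the given orbit, and
$\tau=h_3h_4=(h_1h_2)^{-1}$.

\begin{Lm}\label{span}
The fields $\xi_j=\xi(h_2\tau^jh_3\tau^{-j})$, $j\in\Z$, span a
finite-dimensional space. So do the fields $\xi(\tau^{-j}h_2\tau^jh_3)$.
\end{Lm}

\noindent{\bf Proof.} Let $T_i$ be the square of the $i$-th move. It conjugates
the entries $i$ and $i+1$ by their product. Let $\beta_t$ be the map which
conjugates the second and third entries by $e^{t\xi}$, where $\xi$ is the field
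attached to their product. These maps are holomorphic on the manifold of
quadruples of jets with the same multipliers as $h$. The intersection of
$X_n(h)$ with this manifold is Zariski closed and invariant under all powers of
the $T_i$. So it is invariant under $\beta_t$, and under the flows
$T_3^{-j}\beta_tT_3^j$. The last flow sends $h$ to a quadruple whose first two
entries are
$$
h_1,\qquad e^{t\xi_j}h_2e^{-t\xi_j}.
$$

Apply to $h$ finitely many of these flows, with independent times $t_j$, and
then conjugate by $e^\zeta$. We get a holomorphic map with values in $X_n(h)$.
Its differential at the origin, followed by the projection to the first two
entries, is
$$
(\zeta,(t_j))\mapsto
\Big((1-h_{1*})\zeta,\ \ (1-h_{2*})\big(\zeta+\sum t_j\xi_j\big)\Big).
$$
The operators $1-h_{i*}$ have one-dimensional kernels on the Lie algebra of
$G_n$. So the rank is at least $n+d-2$, where $d$ is the dimension of the span
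of the jets of the chosen $\xi_j$. The rank cannot exceed $\dim X_n(h)$. Hence
$d$ is bounded, independently of $n$ and of the choice. This proves the first
assertion. For the second, use $T_1$ and the last two entries.\bx

\begin{Lm}\label{poly}
{\rm (1)} If $\tau$ is a linear map of infinite order, then
$$
\Xi(a,b):=\xi\big(h_2^{[a]}h_3^{[b]}\big)=\sum_{i,j\ge0}c_{ij}a^ib^jL_{i+j}
$$
is a finite sum.\\
{\rm (2)} For any $\tau$, the fields $(\ad\xi(\tau))^n\,\xi(h_2h_3)$, $n\ge0$,
span a finite-dimensional space.
\end{Lm}

\noindent{\bf Proof.} Consider a field $\zeta(t)=\sum t^j\zeta_j$, where
$\zeta_j$ involves only the $L_n$ with $n\ge j$. Suppose that $\zeta(t)$ lies in
a finite-dimensional space $S$ for infinitely many $t$. Passing to jets, we see
that all $\zeta_j$ lie in $S$. The orders of the non-zero elements of $S$ are
bounded. So $\zeta(t)$ is a polynomial in $t$.

(1) If $\tau=\nu$, the two families in Lemma \ref{span} are $\Xi(1,\nu^{-j})$
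and $\Xi(\nu^j,1)$. By the preceding remark, both indices of a non-zero
$c_{ij}$ are bounded.

(2) If the multiplier of $\tau$ is not a root of unity, we linearize $\tau$.
Then $\xi(\tau)=L_0$, and the claim follows from (1). Otherwise put
$\eta=\xi(\tau)$ and
$$
\zeta(t)=\xi(h_2e^{t\eta}h_3e^{-t\eta}),\qquad\text{so that}\qquad
e^{t\ad\eta}\zeta(t)=\xi(e^{-t\eta}h_2e^{t\eta}h_3).
$$
For $t\in\Z$ the map $e^{t\eta}$ is a power of $\tau$. By Lemma \ref{span} and
the preceding remark, both fields are polynomials in $t$. So
$\partial_t^q\zeta=0$ and $(\partial_t+\ad\eta)^q\zeta=0$ for some $q$. These
two operators commute, and hence $(\ad\eta)^{2q}\zeta=0$. Put $t=0$.\bx

\medskip\noindent
{\bf 4.2.} The sum of the three numbers $\lambda_1+\lambda_j$, $j=2,3,4$, is
$1+2\lambda_1$. So at least one of them is irrational. The moves permute the
multipliers arbitrarily. We may therefore assume that one of two cases occurs:
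\begin{itemize}
\item[(A)] $\lambda_3+\lambda_4$ and $\lambda_2+\lambda_3$ are irrational;
\item[(B)] $\lambda_3+\lambda_4$ is irrational, while $\lambda_1+\lambda_3$ and
$\lambda_1+\lambda_4$ are rational.
\end{itemize}
In case (B) the differences $\lambda_1-\lambda_2$ and $\lambda_3-\lambda_4$ are
rational. So they vanish, and $\lambda_2+\lambda_3=1/2$. In both cases we
conjugate $h$ so that $\tau=\nu$ is linear; it has infinite order.

\begin{Lm}\label{mono}
For some $k\ge1$ we have $\Xi(a,b)=c_0L_0+c(a,b)L_k$. Here $c_0=1$ in case
{\rm (A)} and $c_0=0$ in case {\rm (B)}.
\end{Lm}

\noindent{\bf Proof.} By Lemma \ref{poly}\,(1), the field $\zeta=\xi(h_2h_3)$
is a finite sum $\sum c_iL_i$. Apply Lemma \ref{poly}\,(2) to the quadruple
$(h_4,h_1,h_2,h_3)$. It shows that $\xi(h_1h_2)=L_0$ lies in a
finite-dimensional space invariant under $\ad\zeta$.

Suppose that $\zeta$ has at least two non-linear terms. Let $k>l>0$ be the two
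largest indices with $c_k,c_l\ne0$. The field $\zeta'=k\zeta+[\zeta,L_0]$ also
lies in a finite-dimensional $\ad\zeta$-invariant space. Its highest term is
$(k-l)c_lL_l$. So the highest term of $(\ad\zeta)^n\zeta'$ is
$$
(k-l)\,c_l\,c_k^n\prod_{j=0}^{n-1}(l+jk-k)\cdot L_{l+nk}\neq0 .
$$
These fields are linearly independent, a contradiction.

The same argument applies to the quadruples
$(h_1^{[a]},h_2^{[a]},h_3^{[b]},h_4^{[b]})$, where $a,b$ are powers of $\nu$;
they belong to the orbit. Thus $\Xi(a,b)$ has at most one non-linear term on a
Zariski dense set of pairs $(a,b)$. Its coefficients are polynomials in $a,b$,
and the lemma follows.\bx

\medskip\noindent
{\bf 4.3.} Suppose first that $\Xi\not\equiv0$. In the variable $R=r^{-k}$ the
field $c_0L_0+cL_k$ equals $-k(c_0R+c)\partial_R$. So an element of $G$ which
preserves a non-zero field of this form lies in $A_k$. Hence
$h_2^{[a]}h_3^{[b]}\in A_k$ whenever $\Xi(a,b)\ne0$, and by continuity for all
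$a,b$. Taking $(a,b)=(1,0)$ and $(0,1)$ we get $h_2,h_3\in A_k$. Since $\tau$
is linear, also $h_1,h_4\in A_k$. This is (i).

Suppose now that $\Xi\equiv0$. Then we are in case (B), and
$h_2^{[a]}h_3^{[b]}$ is an involution for all $a,b$. Write
$h_2=e^\alpha\mu_2$ and $h_3=\mu_3e^\beta$, where $\mu_2\mu_3=-1$,
$\alpha=\sum_{i\ge1}\alpha_iL_i$ and $\beta=\sum_{j\ge1}\beta_jL_j$. The cases
$b=0$ and $a=0$ give $\alpha^{[-1]}=-\alpha$ and $\beta^{[-1]}=-\beta$.
Therefore
$$
1=\big(h_2^{[a]}h_3^{[b]}\big)^2
=e^{\alpha^{[a]}}e^{-\beta^{[b]}}e^{-\alpha^{[a]}}e^{\beta^{[b]}} .
$$
So $[\alpha^{[a]},\beta^{[b]}]=0$ for all $a,b$. This means that
$(j-i)\alpha_i\beta_j=0$ for all $i,j$.

If $\alpha$ and $\beta$ are both non-zero, they are multiples of the same
$L_k$, and (i) holds. If $\alpha=0$, then $h_1$ and $h_2$ are linear with equal
multipliers, so $h_1=h_2$. The orbit contains
$(h_2,h_3,h_1,h_1^{-1}h_4h_1)$. Since $(h_2h_3)^2=1$, this quadruple is
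$(h_2,h_3,h_2,h_3)$. If $\beta=0$, then $h_3=h_4$, and the same conclusion
holds for $(h_4h_1h_4^{-1},h_4,h_2,h_3)$. In the last two cases (ii) holds.

The proof of the theorem is complete.\bx

\section{Proof of Theorem \ref{affine}.}
{\bf 5.1.} We first construct an integrating factor. We may assume that
$F=\prod(y-u_ix)$. Write $d(z^{-k})=\Theta\,\omega$. Here $\Theta$ is a
multivalued series over $E^*$ whose leading term has degree $k-4$ and no zeros.
Since $\rho$ takes values in $A_k$, continuation along loops multiplies
$\Theta$ by constants. So $K=\partial_y\Theta/\Theta$ is a single-valued series
$\sum_{n\ge1}K_n$ over $E^*$.

An element of $A_k$ whose multiplier is not a root of unity can be linearized
inside $A_k$. The map $f$ in Lemma \ref{local} linearizes such an element, so
$f\in A_k$. Therefore near $e_i$
$$
\Theta=w^{4-k}(u-\varphi_i(w))^{\kappa_i}\cdot\text{unit},\qquad
\kappa_i=k\lambda_i-1\neq0 .
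$$
Put $Y_i(x)=x\varphi_i(1/x)$. We claim that
\begin{equation}\label{K}
K=\sum_{i=1}^4\frac{\kappa_i}{y-Y_i(x)} .
\end{equation}
Indeed, the coefficient of $w^n$ in the difference of the two sides is an
entire function of $u$. It tends to $0$ as $u\to\infty$, because
$K_n(1,u)=u^{-n}K_n(1/u,1)$. So it vanishes.

Expand (\ref{K}) at $u=\infty$. On the right we get $\sum_jp_j(x)y^{-j-1}$,
where $p_j=\sum_i\kappa_iY_i^j$. On the left only non-negative powers of $x$
occur, since the $K_n$ are holomorphic at $x=0$. So all $p_j$ are polynomials.
The coefficients of $\Phi=\prod(y-Y_i)=y^4+\sum_{j<4}\Phi_jy^j$ satisfy
$$
p_{l+4}+\sum_{j<4}\Phi_j\,p_{l+j}=0,\qquad l=0,1,2,3 .
$$
The determinant of this system is
$\prod\kappa_i\cdot\prod_{i<j}(Y_i-Y_j)^2\ne0$. So the $\Phi_j$ are rational
functions of $x$.

Thus the four branches $y=Y_i(x)$ make up an invariant algebraic curve of
degree four in $y$. The point $x=0$ of $E$ is a regular point of the equation,
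and $E$ is invariant. So the curve does not pass through this point, and its
degree is four. Hence $\Phi$ is a polynomial with leading form $F$.

Let $f_1,\dots,f_p$ be the irreducible factors of $\Phi$. The product $K\Phi$
is the polynomial part of $\Phi\sum p_jy^{-j-1}$, so it lies in $\Co[x,y]$. The
rational function $K\Phi/\partial_y\Phi$ equals $\kappa_i$ on the $i$-th
branch. So it is constant on each curve $f_j=0$. In other words, $\lambda_i$
has a common value $c_j$ on the branches of $f_j$. By (\ref{K}), the quotient
of $\Theta$ by $\prod f_j^{kc_j-1}$ is a series in $1/x$ alone. It is a unit at
$x=0$, so it is constant. Up to a constant factor,
\begin{equation}\label{Theta}
\Theta=\prod_{j=1}^pf_j^{kc_j-1}.
\end{equation}

\noindent
{\bf 5.2.} The curve $\Phi=0$ is not a union of four concurrent lines. Suppose
it is, and move the common point to the origin. The lines are invariant, so $F$
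divides $\omega(\rad)$, and $\omega(\rad)=F$. Thus the center lies on one of
the lines, say on $\ell_1=0$. It is not the common point, where the linear part
of $v$ is scalar. At the center, $\omega$ has a formal integrating factor with
non-zero constant term. The quotient of $\Theta$ by this factor is a first
integral. Its power with exponent $1/\kappa_1$ is a first integral equal to
$\ell_1$ times an invertible power series. This is impossible, since the linear
part of $v$ at the center is invertible.

\medskip\noindent
{\bf 5.3.} Put $\omega'=\omega-\Phi\sum c_j\,df_j/f_j$. If $\omega'=0$, then
(a) holds. Otherwise $\omega'$ has degree $d\le2$, by (\ref{top}). The form
$\Theta\omega'$ is closed, and so is its leading homogeneous part
$\prod\ell_i^{\kappa_i}\cdot\omega'_d$. Since $\kappa_i\neq0$, the curves
$f_j=0$ are invariant for $\omega'$, and the lines $\ell_i=0$ are invariant for
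$\omega'_d$. So $F$ divides $\omega_d'(\rad)$. For reasons of degree
$\omega'_d(\rad)=0$, that is, $\omega'_d$ is a multiple of $x\,dy-y\,dx$.

A closed homogeneous form which annihilates $\rad$ is invariant under
dilations. Hence $(k-4)+(d+1)=0$. If $d=1$, all invariant curves of $\omega'$
are lines through one point, contrary to Section 5.2. So $d=2$ and $k=1$.

The vector field $v'$ of $\omega'$ is then an affine field plus a linear
function times $\rad$. So it is induced by a non-zero linear field $\Lambda$ on
$\Co^3$ with zero trace. We denote a polynomial and its homogenization by the
same letter. Then $\Lambda f_j=\chi_jf_j$ with constants $\chi_j$. Let $m$ be
the result of applying $\Lambda$ to the homogenizing variable. In the affine
plane, $v'(f_j)=(\chi_j-m\deg f_j)f_j$ and $\operatorname{div}v'=-3m$. Since
$\sum(c_j-1)\deg f_j=-3$, the closedness of $\Theta\omega'$ gives
\begin{equation}\label{weights}
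\sum_j(c_j-1)\chi_j=0 .
\end{equation}

\begin{Lm}\label{pencil}
There are a quadratic form $q$ and a linear form $X$ on $\Co^3$, both
annihilated by $\Lambda$, such that $\Phi=q_1q_2$, where $q_1,q_2$ belong to
the pencil spanned by $q$ and $X^2$. If $q_i$ is reducible, its two factors
have the same exponent $c_j$.
\end{Lm}

\noindent{\bf Proof.} Recall that the $c_j$ are irrational and
$\sum c_j\deg f_j=1$. In particular $\Phi$ is reducible. We go through the
Jordan forms of $\Lambda$. The coordinates $X_0,X_1,X_2$ are adapted to the
Jordan form, and eigenvalues are taken up to a common factor.

{\em $\Lambda$ is nilpotent.} Then all $\chi_j=0$. If $\Lambda=X_0\partial_1$,
the $f_j$ depend on $X_0,X_2$ only, which is excluded by Section 5.2. If
$\Lambda=X_0\partial_1+X_1\partial_2$, its kernel is generated by $X=X_0$ and
$q=X_1^2-2X_0X_2$. So $\Phi$ is a quadratic form in $q$ and $X^2$. The members
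of this pencil other than $X^2$ are irreducible, and the lemma follows.

{\em The eigenvalues are $1,1,-2$.} The $f_j$ are also eigenvectors of the
semisimple part of $\Lambda$. So each of them is $X_2$ or a linear form in
$X_0,X_1$. By Section 5.2 the factor $X_2$ occurs, say with exponent $c$. Then
(\ref{weights}) reads $(1-c-3)-2(c-1)=0$. So $c=0$, which is impossible.

{\em The eigenvalues are distinct.} Some $f_j$ is not a coordinate. After
reordering the coordinates, all such factors have the form
$X_1^n-bX_0^aX_2^{n-a}$. Here the coprime integers $0<a<n$ are determined by
$\Lambda$. Since $\Phi$ is reducible, $n\le3$.

If $n=3$, we may take $a=1$, and the eigenvalues are $-5,1,4$. The cubic factor
has some exponent $c$. The other factor is a coordinate, with exponent $1-3c$
and an eigenvalue $\chi\in\{-5,1,4\}$. Now (\ref{weights}) gives
$c(1-\chi)=1$, which is impossible.

If $n=2$, the eigenvalues are $-1,0,1$. By (\ref{weights}), either neither of
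$X_0,X_2$ divides $\Phi$, or both do and have equal exponents. By the parity of
the degree, $X_1$ does not divide $\Phi$. We take $q=X_0X_2$ and $X=X_1$.\bx

\medskip
We return to the affine plane. The product of the leading forms of $q_1$ and
$q_2$ is $F$, so they are coprime. Hence $X$ is not constant, and its linear
part does not divide the leading form of $q_1$. Completing the square, we find
affine coordinates in which, up to constant factors,
$$
X=x,\qquad q_1=y^2+p(x),\qquad q_2=q_1+bx^2,\qquad \deg p=2 .
$$
The form $\omega-\omega'$ is a combination of $q_2\,dq_1$ and $q_1\,dq_2$. So
it is invariant under $y\mapsto-y$. Next, $q_1/x^2$ is a first integral of
$v'$. So $\omega'$ is proportional to
$$
x\,dq_1-2q_1\,dx=2xy\,dy+(xp'-2p-2y^2)\,dx .
$$
Here $xp'\ne2p$, for otherwise $\Phi=0$ would consist of four concurrent lines.
Thus the two coefficients of this form are coprime. As $\omega'$ has degree
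two, it is a constant multiple of this form. Hence $\omega$ is invariant under
$y\mapsto-y$, and $v$ is symmetric.\bx

\section{Proof of Theorem \ref{symm}.}
We construct a family of lines near infinity on which the first integral is an
even function, and then show that these lines are parallel.

\medskip\noindent
{\bf 6.1.} Number the points $e_i$ according to the given quadruple. The two
values taken by the $\lambda_i$ are irrational and have sum $1/2$. So they
give different multipliers. It follows that $\lambda_1=\lambda_3$ and
$\lambda_2=\lambda_4$. Let $\sigma$ be the M\"obius involution of $E$ with
$\sigma e_1=e_3$ and $\sigma e_2=e_4$.

Our standard system is the image, under a homeomorphism, of the system of
radial loops from $0$ in the sphere punctured at $1,i,-1,-i$. This
homeomorphism is isotopic to one induced by a real affine map between the tori
which doubly cover the two spheres (see [FM, Section 2.2.5]). The new
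homeomorphism conjugates multiplication by $-1$ to $\sigma$, since both
involutions lift to translations by half-periods.

We may therefore choose the linear coordinates and the standard system
$\gamma_1,\dots,\gamma_4$ so that the base point is $u=0$, $\sigma(u)=-u$, and
$\sigma\gamma_i=\gamma_{i+2}$ (indices modulo $4$). Then
\begin{equation}\label{inv}
\rho(\sigma\gamma)=\rho(\gamma)\qquad\text{for all }\gamma\in\pi_1(E^*,0).
\end{equation}
Moreover, there is a path $\delta$ in $E^*$ from $0$ to $\infty$ such that
$\delta\cdot(\sigma\delta)^{-1}$ is homotopic to $\gamma_1\gamma_2$. The
monodromy of this loop is the involution $\iota=g_1g_2$. By (\ref{top}), $P_3$
is odd in $y$, and $P_3(1,u)$ has degree three and does not vanish at the
points $u_i$.

\medskip\noindent
{\bf 6.2.} Let $\eps$ be a formal variable and
$\theta,m\in\eps\,\Co[[\eps]]$. Consider the line $x=\eps^{-1}+\theta y$ with
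the parameter $t$ defined by $y=(t+m)/\eps$. On this line
$$
u=\frac{t+m}{1+\theta(t+m)},\qquad w=\frac{\eps}{1+\theta(t+m)} .
$$
It meets the curve $u=\varphi_i(w)$ at a point $t=t_i$, where
$$
t_i=u_i+u_i^2\theta-m+\varphi_i'(0)\eps+\text{higher terms in }\eps,\theta,m.
$$
Since $u_1^2\ne u_2^2$, the implicit function theorem gives unique series
$\theta(\eps)$, $m(\eps)$ such that
\begin{equation}\label{pairs}
t_3=-t_1,\qquad t_4=-t_2 .
\end{equation}
We fix these series. The restriction of $z$ to the line is a series
$\psi(t)=\sum_{n\ge1}\psi_n(t)\eps^n$ with $\psi_1=z_1$. Its coefficients are
multivalued holomorphic functions on $\Co\setminus\{u_1,\dots,u_4\}$, and its
monodromy is $\rho$. Near $u=\infty$ each branch of $z$ has the form
$\sum_{n\ge1}b_n(x/y)y^{-n}$ with holomorphic $b_n$. On our line
$x/y=\theta+1/(t+m)$ and $1/y=\eps/(t+m)$. So each branch of $\psi_n$ is
holomorphic at $t=\infty$ and vanishes there.

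\begin{Lm}\label{even}
The germ of $\psi$ at $t=0$ is even.
\end{Lm}

\noindent{\bf Proof.} Put $\widetilde\psi(t)=\psi(-t)$. By (\ref{inv}) its
monodromy is also $\rho$. The function $\psi_1$ is even. Suppose that $n\ge2$
and that $\psi_j$ is even for $j<n$. Put
$\Delta=(\psi_n-\widetilde\psi_n)/\psi_1$. For $g\in G$ with multiplier $\mu$
we have
$$
g(\psi)-g(\widetilde\psi)\equiv\mu(\psi-\widetilde\psi)\pmod{\eps^{n+1}} .
$$
So $\Delta$ is single-valued.

Continue $\psi$ and $\widetilde\psi$ along the same path to a neighbourhood of
$u_i$. By Lemma \ref{local}, by (\ref{pairs}) and by the equality
$\lambda_{i+2}=\lambda_i$,
$$
\psi=f\big(\eps(t-t_i)^{-\lambda_i}U\big),\qquad
\widetilde\psi=\tilde f\big(\eps(t-t_i)^{-\lambda_i}\widetilde U\big).
$$
Here $U,\widetilde U$ are invertible series in $\eps$ with coefficients
holomorphic at $u_i$. The maps $f$ and $\tilde f$ linearize the same element of
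$G$. So they differ by a linear map, and we may take $\tilde f=f$. Then
$U/\widetilde U\equiv1+\Delta\eps^{n-1}$ modulo $\eps^n$. Thus $\Delta$ is
holomorphic at $u_i$.

It is also bounded at infinity, where $\psi_1$ has a simple zero. So $\Delta$
is constant. Since $\Delta(0)=0$, the function $\psi_n$ is even.\bx

\begin{Lm}\label{alg}
Write the restriction of $\omega$ to the line as $\eps^{-4}T(t)\,dt$. Then the
cubic polynomial $T$ is odd. The series $\theta(\eps)$ and $m(\eps)$ are
algebraic, and in particular convergent.
\end{Lm}

\noindent{\bf Proof.} We have $T\equiv P_3(1,t)$ modulo $\eps$. Over $E^*$ the
form $dz$ is a unit times $w^5\omega$. So $\partial_t\psi=\eps\,T\,W$, where
$W$ is a series in $\eps$ whose coefficients continue holomorphically along all
paths avoiding the $u_i$, and whose constant term has no zeros. By Lemma
\ref{even},
$$
T(-t)/T(t)=-W(t)/W(-t).
$$
The coefficients of the powers of $\eps$ on the left are rational functions of
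$t$, holomorphic at the $u_i$ and at $\infty$. The right side shows that they
have no other poles. So they are constant. Letting $t\to\infty$ we get
$T(-t)=-T(t)$.

Write $T=\sum_{j=0}^3 d_j\,(t+m)^j$. The $d_j$ are polynomials in $\eps$ and
$\theta$. As $T$ is odd,
$$
m=-\frac{d_2}{3d_3},\qquad 2d_2^3-9d_1d_2d_3+27d_0d_3^2=0 .
$$
The second equation is not an identity in independent variables $\eps,\theta$.
Indeed, for $\eps=0$ and $\theta=1/u_1$, formula (\ref{top}) gives $d_3=0$ and,
up to a non-zero constant,
$$
d_2=u_1(1-\lambda_1)\prod_{i>1}(1-u_i/u_1)\neq0 .
$$
So $\theta(\eps)$ is algebraic, and then so is $m(\eps)$.\bx

\medskip\noindent
{\bf 6.3.} We show that $\theta\equiv0$. Let $\sum b_n(x/y)y^{-n}$ be the
continuation of $z$ along $\delta$. For numbers $\eps\ne0$, $\theta$, $m$, with
$\theta$ small, restrict this series to the line $x=\eps^{-1}+\theta y$ and
expand it in powers of
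$$
r=\frac1{y-m/\eps}=\frac\eps t .
$$
We obtain an element $\Psi(r)=\sum\Psi_nr^n$ of $G$. The functions
$\eps^n\Psi_n$ are polynomials in $\eps$, in $m$, and in the values of the
$b_j$ and their derivatives at $\theta$. So they are holomorphic at
$\eps=\theta=m=0$. They also continue along any path on which the point
$u=1/\theta$ stays in $E^*$. When $(\eps,\theta,m)$ describes such a closed
path, $\Psi$ is replaced by $g\circ\Psi$, where $g$ is the monodromy of the
loop described by $1/\theta$, attached to the base point by $\delta$.

Continue the identity $\psi=\widetilde\psi$ along $\delta$. The branches of $z$
reached along $\delta$ and along $\sigma\delta$ differ by $\iota$. So we get
\begin{equation}\label{iota}
\Psi(-r)=\iota(\Psi(r))
\end{equation}
on the arc $(\eps,\theta(\eps),m(\eps))$. By Lemma \ref{alg} this arc lies on
an irreducible algebraic curve. Remove from the curve its singular points and
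the points where $\eps=0$ or $\theta\in\{1/u_1,\dots,1/u_4\}$. What remains is
a smooth connected curve $S$, and (\ref{iota}) continues along all paths in
$S$.

Suppose that $\theta\not\equiv0$. Then $1/\theta:S\to E^*$ is a non-constant
morphism. By $(*)$ of Section 3.3, identity (\ref{iota}) holds for
$g\circ\Psi$ for all $g$ in a subgroup of finite index of the monodromy group.
For such $g$,
$$
\iota g\,\Psi(r)=g\,\Psi(-r)=g\iota\,\Psi(r).
$$
So $\iota$ commutes with some power $g_1^n$, $n\ge1$. The multiplier of $g_1$
is not a root of unity. Hence $\iota$ is linear in the linearizing coordinate
of $g_1$. Thus $\iota=g_1g_2$ commutes with $g_1$, contrary to the hypothesis.

\medskip\noindent
{\bf 6.4.} So our lines are $x=1/\eps$. By Lemma \ref{alg}, $m/\eps$ is the
mean of the roots of the cubic polynomial $P(1/\eps,\cdot)$. The coefficients
of $y^3$ and $y^2$ in $P$ are constants, since $P_3$ is odd in $y$. So $m/\eps$
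is a constant, and after a translation in $y$ we have $m=0$, $t=u$, $\eps=w$.
Now $P$ is odd in $y$ by Lemma \ref{alg}, and $z$ is even in $y$ by Lemma
\ref{even}. Therefore $Q=-P\,z_x/z_y$ is even in $y$.

The proof of the theorem is complete.\bx

\section{Proofs of Theorem \ref{main} and Corollary \ref{zar}.}
{\bf Proof of Theorem \ref{main}.} {\em Necessity.} Suppose that the origin is
a center. By Theorem \ref{finite} we may apply Theorem \ref{orbits} to the
monodromy at infinity. If (ii) holds and $g_1,g_2$ commute, then they are
simultaneously linearizable, so (i) holds as well. By Theorems \ref{affine} and
\ref{symm}, the field satisfies (a) or is symmetric. If it is symmetric and the
axis passes through the center, we have (b).

It remains to show that a symmetric field with a center off the axis satisfies
(a). Let the axis be $y=0$ and the center be $(0,y_0)$, $y_0\ne0$. The form $F$
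is even in $y$ and has no multiple factors, so $F(0,1)\ne0$. After
multiplication by a constant, $P=yY$, where $Y=y^2+b(x)$ and $\deg b\le2$. Then
$$
2\omega=Y\,dY+(f(x)Y+g(x))\,dx,\qquad \deg f\le1,\quad\deg g\le3 .
$$
The functions $x,Y$ are local coordinates vanishing at the center. The
conditions on the linear part give $f=\alpha x$ and
$g=\beta_1x+\beta_2x^2+\beta_3x^3$ with $\beta_1\ne0$.

Let $\frac12(Y^2+\beta_1x^2)+H_3+H_4+\dots$ be a first integral. Comparing
terms of degrees three and four, we find
$H_3=\beta_2x^3/3-\alpha Y^3/(3\beta_1)$ and
$$
(Y\partial_x-\beta_1x\partial_Y)H_4
=-\frac{\alpha}{\beta_1}\,(\beta_2x^2Y^2+\alpha xY^3).
$$
The monomial $xY^3$ lies in the image of the operator on the left, and
$x^2Y^2$ does not. So $\alpha\beta_2=0$. If $\alpha=0$, then $\omega$ is closed
and all $\lambda_i=1/4$. Hence $\beta_2=0$. Also $\beta_3\neq0$, since $P_3$
and $Q_3$ are coprime. With $X=x^2+\beta_1/\beta_3$ we get
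$$
4\omega=2Y\,dY+(\alpha Y+\beta_3X)\,dX .
$$
The polynomial $\Phi=2Y^2+\alpha XY+\beta_3X^2$ has leading form $2F$. So it is
a product of two non-proportional linear forms in $X,Y$. As in (\ref{top}),
$\omega/\Phi$ is a combination of their logarithmic differentials. This is (a).

{\em Sufficiency.} This part is classical. In case (b), $\omega$ is the
pullback under $(x,y)\mapsto(x,y^2)$ of a form which does not vanish at the
origin. The pullback of a local first integral of that form has a
non-degenerate critical point.

In case (a), put $\Phi=f_1\cdots f_p$. If $\Phi(0)\neq0$, we integrate the
closed form $\omega/\Phi$. Let $\Phi(0)=0$. The curve $\Phi=0$ is reduced, and
it is invariant because all $c_j\ne0$. So its branches at $0$ are among the two
separatrices of $v$. Both occur, since otherwise $\omega(0)\neq0$. In local
coordinates $x',y'$ having these branches as axes,
$$
\omega/\Phi=c\,dx'/x'+c'\,dy'/y'+dh,
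$$
where $h$ is holomorphic. The eigenvalues are opposite, so $c=c'$. Then
$x'y'e^{h/c}$ is the required first integral.\bx

\medskip\noindent
{\bf Proof of Corollary \ref{zar}.} The cubic fields with a center at the
origin which satisfy neither (a) nor (b) form a constructible set. So the set
$\Sigma$ of their forms $\omega_3$ is constructible. The resonant forms are a
countable union of algebraic sets. Each of these consists of the forms which
violate (1), together with those for which a given relation forbidden by (2) or
(3) holds. By Theorem \ref{main} this union contains $\Sigma$.

An irreducible complex variety is not a countable union of proper subvarieties.
So finitely many of these sets already cover $\Sigma$. Add to them the set on
which (1) fails or some $\lambda_i$ is zero. The complement is the open set
required in (1), because the proof of sufficiency above uses only condition (1)
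of Definition \ref{nr} and the inequalities $\lambda_i\neq0$.

A component which contains a non-resonant field meets the preimage of this open
set. So its generic point lies in the preimage. This proves (2).\bx

\end{document}
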